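\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\dbB}{\partial_B\bar\partial_B}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Positive Ricci curvature and infinite topological type]{K\"ahler manifolds with positive Ricci curvature\\ and infinite topological type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B$ be a complete K\"ahler manifold with nonnegative Ricci curvature and a slowly growing strictly plurisubharmonic function. We first deform the K\"ahler structure of $B\times\CC$ by an imaginary time flow, generated by a function of the moment map of $\CC$ which varies over $B$. Second, under some regularity assumptions on $B$, we choose this function so that the new metric is complete and has positive Ricci curvature. Finally, we verify the assumptions for a Ricci-flat surface of infinite topological type. In every dimension $n\ge3$ this gives a complete K\"ahler manifold with $\Ric>0$, bounded curvature and $b_2=\infty$, which answers in the negative Yau's question on the compactification of complete K\"ahler manifolds with positive Ricci curvature.
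\end{abstract}

\maketitle

\section{Introduction}

A central question about noncompact K\"ahler manifolds is whether positive curvature forces the complex structure to be of finite type. Yau asked whether every complete noncompact K\"ahler manifold with positive Ricci curvature is biholomorphic to a Zariski open subset of a compact K\"ahler manifold (see \cite{Yau} and the introduction of \cite{Liu}). In this paper we show that the answer is no in every dimension $n\ge3$. We first construct a family of K\"ahler forms on a product $B\times\CC$ from functions of the moment map of the second factor. Second we find a member of this family with positive Ricci curvature. Finally we apply the result to a base $B$ of infinite topological type.

Mok \cite{Mok} gave a positive answer to Yau's question assuming maximal volume growth, quadratic curvature decay and $\int\Ric^n<\infty$, and G.~Liu \cite{Liu} removed the last assumption. For positive bisectional curvature, the recent preprint \cite{OAI} proves that the manifold is $\CC^n$. In the other direction, Anderson, Kronheimer and LeBrun \cite{AKL} found Ricci-flat K\"ahler surfaces of infinite topological type, and Sha and Yang \cite{SY} found Riemannian manifolds of infinite topological type with $\Ric>0$. We know of no earlier example which is K\"ahler and has $\Ric>0$.

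Our starting point is the idea of Leung and Wang \cite{LW}. They observed that the imaginary time flow of a convex function $\varphi$ of a moment map can be written down explicitly: it multiplies each coordinate by the exponential of a derivative of $\varphi$, and convexity keeps the result nondegenerate. The flow shortens the orbits, and for a suitable $\varphi$ it turns the flat plane into Hamilton's cigar $F$. We let $\varphi$ depend also on a point of $B$. Write $w$ for the coordinate on $F$, and put $\mu=\log(1+|w|^2)$ and $\Theta=1-e^{-\mu}$.

\begin{theorem}(Theorem \ref{thm-flow})
Let $(B,\omega_B)$ be a complete K\"ahler manifold of dimension $m$ and let $\chi\in C^\infty(B)$. Suppose that $v(b,\mu)$ satisfies the regularity and convexity conditions of Subsection \ref{sub-flow} and solves
\[
1+\Theta v_{\mu\mu}=\frac{(\omega_B-\ii\,\dbB v)^m}{\omega_B^m}\,\big(\Theta+e^{-\mu}e^{\chi-v_\mu}\big).
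\]
Then $W=we^{v_\mu/2}$ is the fibre coordinate of a complete K\"ahler metric $\omega_v$ on $B\times\CC$ with
\[
\Ric(\omega_v)=\Ric(\omega_B)+\ddb\log(|W|^2+e^{\chi}).
\]
\end{theorem}

The last term is positive when $\chi$ is strictly plurisubharmonic. To solve the equation we make the following assumption.

\begin{enumerate}
\item[$(*)$:] $(B,\omega_B)$ is a complete noncompact K\"ahler manifold of dimension $m$ with $\Ric\ge0$, whose curvature tensor and its covariant derivatives are bounded. A circle acts on $B$ by holomorphic isometries, with an isolated fixed point $o$. There is an invariant smooth function $\rho\ge1$ such that:
\begin{enumerate}
\item[(a)] $\rho$ is comparable to $1+d(o,\cdot)$, $|\nabla\rho|\le C$, and $|\nabla^j\rho|\le C_j\rho^{-3/4}$ for $j\ge2$;
\item[(b)] $\rho^{1/4}$ is strictly plurisubharmonic;
\item[(c)] for every invariant smooth function $h$, every $b\in B$ and every $L\ge1$,
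\[
|\nabla^2h(b)|\le CL^{1/8}\sup_{B(b,L)}\big(L^{-2}|h|+|\Delta h|+L|\nabla\Delta h|\big).
\]
\end{enumerate}
\end{enumerate}

\begin{theorem}(Theorem \ref{thm-exist})
Under the assumption $(*)$, the complex manifold $B\times\CC$ has a complete K\"ahler metric with positive Ricci curvature and bounded curvature tensor.
\end{theorem}

The short orbits are what makes this possible. Near the tip of the cigar we must take $v\approx\mu\chi$, which changes the metric of $B$ by $\mu\,\ddb\chi$. We can cut this term off at fibre distance $\rho$. On the cigar this means $\mu\approx\rho$, whereas on the flat plane it would mean $\mu\approx\rho^2$. Hence the error has size about $\chi/\rho$ instead of $\chi$, and it decays although $\chi$ is unbounded. We remove the error with the heat kernel of $B\times F$ and a contraction argument.

In Theorem \ref{thm-base} we verify $(*)$ for one of the surfaces of \cite{AKL}. This gives our main result.

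\begin{theorem}(Theorem \ref{thm-main})
For every $n\ge3$ there is a Stein manifold $M$ of dimension $n$ with $b_2(M)=\infty$ which carries a complete K\"ahler metric with positive Ricci curvature and bounded curvature tensor. It is not homotopy equivalent to a Zariski open subset of any compact complex space.
\end{theorem}

A related question, which comes from Yau's proposed extension of the Cohn-Vossen inequality, is whether $\int\Ric^n$ is finite (see \cite{Yang}). Datar, Pingali and Seshadri \cite{DPS} proved this for positive sectional curvature. Positive Ricci curvature is not enough, even on the simplest manifold.

\begin{theorem}(Theorem \ref{thm-top})
For every $n\ge2$ there is a complete K\"ahler metric on $\CC^n$ with positive Ricci curvature, bounded curvature tensor and $\int_{\CC^n}\Ric^n=\infty$.
\end{theorem}

Our examples do not have maximal volume growth, and we do not decide Yau's compactification question for surfaces. The imaginary time flow was studied earlier by Mour\~ao and Nunes \cite{MN}, and the toric case of \cite{LW} is in \cite{BFMN}. Legendre transforms in the moment map are a classical way to describe invariant K\"ahler metrics \cite{BG,HKLR,Le,PP}, and formula \eqref{eq-form} below is of this known type.

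\section{Preliminaries}

In this section we fix notation and recall the results used in Section \ref{sec-main}.

\subsection{H\"older norms}
For a K\"ahler form $\ii g_{i\bar j}dz^i\wedge d\bar z^j$ we write $\Delta=g^{i\bar j}\partial_i\partial_{\bar j}$, which is half of the Laplace--Beltrami operator. The letters $C$ and $c$ denote positive constants which may change from line to line.

Suppose that a complete manifold has bounded curvature with bounded covariant derivatives. Then the exponential map at $p$ is a local diffeomorphism on a ball of fixed radius, and the pulled back metric is uniformly controlled there. For a tensor $T$ we denote by $|T|_p$ the $C^{4,1/2}$ norm of its pull-back to this ball. We always apply interior elliptic and parabolic estimates on such balls, as in \cite{TY}, so no bound on the injectivity radius is needed.

\subsection{Leung--Wang's flow and the cigar}
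Consider the flat plane with coordinate $y=\sqrt\mu\,e^{\ii\theta}$, symplectic form $d\mu\wedge d\theta$ and moment map $\mu=|y|^2$. Up to normalization, the imaginary time flow of a convex function $\varphi(\mu)$ in \cite{LW} replaces $y$ by the new holomorphic coordinate $w=ye^{\varphi'(\mu)/2}$. We use only this formula, and verify directly the properties we need.

Take $\varphi'(\mu)=\log\big((e^\mu-1)/\mu\big)$, which is increasing. Then $|w|^2=e^\mu-1$, and we obtain Hamilton's cigar $F$ \cite{Ham}:
\[
\omega_F=\frac{\ii\,dw\wedge d\bar w}{1+|w|^2},\qquad g_F=\frac{d\mu^2}{2\Theta}+2\Theta\,d\theta^2,\qquad \Theta=1-e^{-\mu}.
\]
It is complete, has positive curvature, and its curvature is bounded with all derivatives. The derivatives of $\mu$ of positive order are bounded, and $1+\mu$ is comparable to $1+d(0,\cdot)$. A K\"ahler potential is
\[
\mathcal F_0=\int_0^{|w|^2}\frac{\log(1+t)}{t}\,dt .
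\]
With $s=\log|w|^2$ we have $d\mathcal F_0/ds=\mu$ and $d\mu/ds=\Theta$. For a rotation invariant function $h$,
\begin{equation}\label{eq-radial}
\Delta_Fh=\Theta h_{\mu\mu}+e^{-\mu}h_\mu,\qquad
h_\mu=\frac1\Theta\int_0^\mu\Delta_Fh\,d\mu'=\frac\mu\Theta\int_0^1(\Delta_Fh)(\sqrt\tau\,y)\,d\tau .
\end{equation}
In particular $h_\mu$ and $\Theta h_{\mu\mu}$ are as regular as $\Delta_Fh$, also at $w=0$ and in the presence of parameters.

\subsection{Li--Yau's heat kernel estimates}
Let $Y$ be a complete noncompact K\"ahler manifold with $\Ric\ge0$, and let $H_t$ be the kernel of $e^{t\Delta}$. We write $|B(p,r)|$ for the volume of a ball.

\begin{theorem}\label{thm-heat}\cite{LY,Da}
For $i,j\in\{0,1\}$ and all $t>0$,
\[
|\nabla_p^i\Delta_p^jH_t(p,q)|\le\frac{C\,t^{-i/2-j}}{|B(p,\sqrt t)|}\exp\Big(-\frac{d(p,q)^2}{Ct}\Big).
\]
\end{theorem}

The case $i=j=1$ follows from the other cases and the semigroup property. We also use the Bishop--Gromov inequality and the Calabi--Yau linear growth estimate \cite[Chapter I]{ScY}, in the form
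\begin{equation}\label{eq-volume}
c\,\frac{r'}{r}\le\frac{|B(p,r')|}{|B(p,r)|}\le\Big(\frac{r'}{r}\Big)^{\dim_\RR Y}\qquad(0<r\le r').
\end{equation}

\subsection{Anderson--Kronheimer--LeBrun's surfaces}\label{sub-akl}
Let $\mathcal P\subset\RR^3$ be a discrete set such that
\[
V(x)=\sum_{p\in\mathcal P}\frac1{2|x-p|}
\]
converges off $\mathcal P$. Over $\RR^3\setminus\mathcal P$ there is a circle bundle with a connection form $\eta$ satisfying $d\eta=*dV$. Adding one fixed point over each $p$ gives a smooth $4$-manifold with a proper projection $\pi$ to $\RR^3$.

\begin{theorem}\cite{GH,AKL}
The metric $g=V|dx|^2+V^{-1}\eta^2$ extends smoothly to this manifold. It is Ricci-flat and K\"ahler for the complex structure given by $Jdx_1=V^{-1}\eta$ and $Jdx_2=dx_3$, with K\"ahler form $\omega=dx_1\wedge\eta+V\,dx_2\wedge dx_3$. The circle acts by holomorphic isometries.
\end{theorem}

For an invariant function $h$ one has
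\begin{equation}\label{eq-gh}
\Delta_{\RR^3}h=2V\Delta h,\qquad |\partial h|^2=\frac1{2V}|\nabla_{\RR^3}h|^2 .
\end{equation}
If $\mathcal P$ lies on a line, then the segments between consecutive points lift to $2$-spheres. Any $k$ consecutive ones have the nondegenerate intersection matrix of type $A_k$. So $b_2=\infty$ when $\mathcal P$ is infinite.

\section{Main results}\label{sec-main}

\subsection{Construction of K\"ahler forms by imaginary time flow}\label{sub-flow}
Let $(B,\omega_B)$ be a complete K\"ahler manifold of dimension $m$, and let $v\in C^{6,1/2}_{\rm loc}(B\times F)$ be invariant under the rotation of $F$. Derivatives along $B$ are taken at fixed $\mu$. We assume
\begin{equation}\label{eq-convex}
\Lambda:=1+\Theta v_{\mu\mu}\ge\tfrac12,\qquad \omega_{B,v}:=\omega_B-\ii\,\dbB v\ge\tfrac12\omega_B .
\end{equation}
Replacing $\varphi$ by $\varphi+v$ in the flow gives the map
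\[
\Psi_v:B\times F\to B\times\CC,\qquad (b,w)\mapsto(b,W),\qquad W=we^{v_\mu/2}.
\]
Put $D=\omega_{B,v}^m/\omega_B^m$ and $\mathcal F=\mathcal F_0+\mu v_\mu-v$.

\begin{theorem}\label{thm-flow}
Assume \eqref{eq-convex}. Then $\Psi_v$ is a $C^4$ diffeomorphism. If moreover
\begin{equation}\label{eq-main}
\Lambda=D\,\big(\Theta+e^{-\mu}e^{\chi-v_\mu}\big)
\end{equation}
for some $\chi\in C^\infty(B)$, then $\omega_v=\omega_B+\ddb(\mathcal F\circ\Psi_v^{-1})$ is a smooth complete K\"ahler form on $B\times\CC$, and
\begin{equation}\label{eq-ricci}
\Ric(\omega_v)=\Ric(\omega_B)+\ddb\log(|W|^2+e^\chi).
\end{equation}
\end{theorem}

\begin{proof}
By \eqref{eq-radial}, $\Psi_v$ and $\mathcal F$ are of class $C^4$. Let $S=\log|W|^2=s+v_\mu$. Then $\partial S/\partial s=\Lambda\ge\frac12$, so $\Psi_v$ is bijective on each fibre and is a local diffeomorphism where $w\neq0$. At $w=0$ its differential is $\mathrm{id}\oplus e^{v_\mu/2}$. Hence it is a diffeomorphism.

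We now compute on $\{W\ne0\}$, in the complex structure of $B\times\CC$. Since $d\mathcal F_0=\mu\,ds$, we have $d\mathcal F=\mu\,dS-d_Bv$. Also $dS=(\Lambda/\Theta)\,d\mu+d_Bv_\mu$. Put $\alpha=dW/W-\partial_Bv_\mu$. Taking types gives
\[
\bar\partial\mathcal F=\mu\,\frac{d\bar W}{\bar W}-\bar\partial_Bv,\qquad \partial\mu=\frac\Theta\Lambda\,\alpha .
\]
Therefore
\begin{equation}\label{eq-form}
\omega_v=\omega_{B,v}+\frac\Theta\Lambda\,\ii\,\alpha\wedge\bar\alpha .
\end{equation}
If $g_{B,v}$ is the metric of $\omega_{B,v}$, the corresponding Riemannian metric is
\begin{equation}\label{eq-metric}
\Psi_v^*g_v=g_{B,v}+\frac\Lambda{2\Theta}\,d\mu^2+\frac{2\Theta}\Lambda\big(d\theta-\operatorname{Im}\partial_Bv_\mu\big)^2 .
\end{equation}
Since $\Theta/|W|^2=e^{-\mu-v_\mu}$, equations \eqref{eq-form} and \eqref{eq-main} give
\begin{equation}\label{eq-ma}
\omega_v^{m+1}=(m+1)\,\frac{\omega_B^m\wedge\ii\,dW\wedge d\bar W}{|W|^2+e^\chi}.
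\end{equation}
By continuity, $\omega_v\ge0$ and \eqref{eq-ma} hold along $W=0$ too. So $\omega_v$ is positive everywhere. Its potential is a $C^4$ solution of a nondegenerate complex Monge--Amp\`ere equation with smooth data, and is therefore smooth. Formula \eqref{eq-ricci} follows from \eqref{eq-ma}.

Finally, \eqref{eq-metric} gives $\Psi_v^*g_v\ge\frac12g_B+\frac14d\mu^2$. The map $(b,\mu)$ to $B\times[0,\infty)$ is proper, so $g_v$ is complete.
\end{proof}

\subsection{The Poisson equation on $B\times F$}
In this subsection and the next we assume $(*)$. We give $N=B\times F$ the product metric, which has $\Ric\ge0$. The torus $T^2$ acts on $N$ and fixes $O=(o,0)$. The function $R=\rho+\mu$ is comparable to $1+d(O,\cdot)$. Define
\[
\|T\|_\beta=\sup_{p\in N}R(p)^\beta\,|T|_p,\qquad
\|\zeta\|'=\sup_{p\in N}\frac{\rho(p)^{1/4}}{1+\mu(p)}\,|\zeta|_p .
\]
Let $\mathcal C$ be the Banach space of $T^2$-invariant functions $f$ with $\|f\|_{1/2}<\infty$.

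\begin{lemma}\label{lem-gauss}
For every $A>0$ there is $C$ such that, for all $p\in N$ and $t>0$,
\[
\frac1{|B(p,\sqrt t)|}\int_Ne^{-d(p,q)^2/(At)}R(q)^{-1/2}\,dq\le C\big(R(p)+\sqrt t\big)^{-1/2}.
\]
\end{lemma}

\begin{proof}
We may replace $R$ by $1+d(O,\cdot)$. Let $\lambda=(R(p)+\sqrt t)/4$ and $E=\{R\le\lambda\}$. By the upper bound in \eqref{eq-volume}, the Gaussian has bounded total mass, so $N\setminus E$ contributes at most $C\lambda^{-1/2}$. Summing the lower bound in \eqref{eq-volume} over dyadic shells, and using $B(O,\lambda)\subset B(p,5\lambda)$, we get
\[
\int_ER^{-1/2}\le C\lambda^{-1/2}|B(O,\lambda)|\le C\lambda^{-1/2}\big(\lambda/\sqrt t\big)^{2m+2}|B(p,\sqrt t)| .
\]
If $R(p)\le\sqrt t$, then $\lambda/\sqrt t$ is bounded. Otherwise $d(p,E)\ge\lambda$, and the Gaussian factor absorbs the power of $\lambda/\sqrt t$.
\end{proof}

\begin{theorem}\label{thm-poisson}
Under the assumption $(*)$, there is a linear map $G$ from $\mathcal C$ to the invariant functions in $C^{6,1/2}_{\rm loc}(N)$ such that $u=Gf$ satisfies $\Delta u=f$ and
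\[
\|\partial\bar\partial u\|_{1/4}+\|u_\mu\|'+\|\Theta u_{\mu\mu}\|_{1/4}\le C\|f\|_{1/2}.
\]
\end{theorem}

\begin{proof}
Let $\|f\|_{1/2}\le1$ and $f_t=e^{t\Delta}f$. This function is invariant. The heat kernel of $N$ is the product of those of $B$ and $F$. Applying Theorem \ref{thm-heat} to each factor, and then Lemma \ref{lem-gauss}, we obtain
\begin{equation}\label{eq-heat}
|f_t|+t|\Delta_Bf_t|+t|\Delta_Ff_t|+t|\nabla_B\nabla_Ff_t|+t^{3/2}|\nabla_B\Delta_Bf_t|\le C(R+\sqrt t)^{-1/2}.
\end{equation}
For $t\ge1$ we apply (c) to $f_t(\cdot,w)$ with $L=\sqrt t$. The quantity $R+\sqrt t$ changes by a bounded factor on a ball of radius $\sqrt t$. Together with \eqref{eq-heat}, this gives
\begin{equation}\label{eq-hess}
|\nabla_B^2f_t|+|\partial\bar\partial f_t|\le Ct^{-15/16}(R+\sqrt t)^{-1/2}\qquad(t\ge1).
\end{equation}

Since $o$ is an isolated fixed point, $\nabla_Bf_t(O)=0$. So \eqref{eq-hess} gives
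\[
|f_t(b,0)-f_t(O)|\le Cd(o,b)^2\,t^{-19/16}.
\]
By \eqref{eq-radial} and \eqref{eq-heat}, $|f_t(b,w)-f_t(b,0)|\le C(1+\mu)^2t^{-5/4}$. Hence we can define
\[
u=u_1+u_2,\qquad u_1=-\int_0^1f_t\,dt,\qquad u_2=-\int_1^\infty\big(f_t-f_t(O)\big)\,dt,
\]
where the second integral converges locally uniformly. As $f_t\to0$ uniformly, we have $\Delta u_1=f-f_1$ and $\Delta u_2=f_1$. Thus $\Delta u=f$, and $u\in C^{6,1/2}_{\rm loc}$.

By \eqref{eq-heat} and interior parabolic estimates, $\|f_1\|_{1/2}\le C$. Also $|u_1|\le CR^{-1/2}$, so Schauder estimates give $|\partial\bar\partial u_1|\le CR^{-1/2}$. By \eqref{eq-hess},
\[
|\partial\bar\partial u_2|\le C\int_1^\infty t^{-15/16}(R+\sqrt t)^{-1/2}dt\le CR^{-3/8}.
\]
The Hodge Laplacian of a K\"ahler metric commutes with $\partial\bar\partial$. Hence the form $\partial\bar\partial u$ satisfies an elliptic system with uniformly controlled coefficients, whose right side is a constant multiple of $\partial\bar\partial f$. Schauder estimates for this system yield $\|\partial\bar\partial u\|_{1/4}\le C$.

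In particular $\|\Delta_Fu\|_{1/4}\le C$. Since $R\ge\rho$, the two integral formulas in \eqref{eq-radial}, used for $\mu\ge1$ and for $\mu\le2$ respectively, give $\|u_\mu\|'\le C$. Finally $\Theta u_{\mu\mu}=\Delta_Fu-e^{-\mu}u_\mu$, and $(1+\mu)e^{-\mu}\rho^{-1/4}\le CR^{-1/4}$.
\end{proof}

\subsection{Construction of metrics with positive Ricci curvature}
We now solve \eqref{eq-main} with $\chi=\eps\rho^{1/4}$.

\begin{theorem}\label{thm-exist}
Under the assumption $(*)$, for all small $\eps>0$ there is a complete K\"ahler form $\omega_v$ on $B\times\CC$ satisfying \eqref{eq-ricci} with $\chi=\eps\rho^{1/4}$. It has positive Ricci curvature and bounded curvature tensor, and it is bi-Lipschitz to $B\times F$.
\end{theorem}

\begin{proof}
Put $\zeta=\chi-v_\mu$. By \eqref{eq-radial},
\begin{equation}\label{eq-linear}
\Delta v-e^{-\mu}\chi=\Delta_Bv+\Theta v_{\mu\mu}-e^{-\mu}\zeta .
\end{equation}
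So \eqref{eq-main} is equivalent to $\Delta v-e^{-\mu}\chi=Q(v)$, where
\[
Q(v)=(D-1+\Delta_Bv)+(D-1)\,e^{-\mu}(e^\zeta-1)+e^{-\mu}(e^\zeta-1-\zeta).
\]
We divide the proof into four steps.

\emph{Step 1: the nonlinear term.} The function $Q(v)$ depends only on the pair $(\dbB v,\zeta)$, and vanishes to second order at the zero pair. We measure a pair by $\|\dbB v\|_{1/4}+\|\zeta\|'$. Suppose that this is at most $\sigma$, with $\sigma$ small. Then $|\zeta|\le C\sigma(1+\mu)$, so $e^{-\mu+|\zeta|}\le Ce^{-\mu/2}$. Derivatives of $e^\zeta$ only add powers of $1+\mu$, and
\[
(1+\mu)^je^{-\mu/2}\rho^{-1/2}\le C_jR^{-1/2}\qquad(j\ge0).
\]
Moreover $D-1+\Delta_Bv$ is a polynomial in $\dbB v$ with no terms of degree less than two. It follows that $\|Q(v)\|_{1/2}\le C\sigma^2$. The same estimates, applied to the differential of $Q$, show that $Q$ is $C\sigma$-Lipschitz from the pairs of size at most $\sigma$ to the norm $\|\cdot\|_{1/2}$.

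\emph{Step 2: an approximate solution.} Fix a smooth function $\kappa$ on $[0,\infty)$ with $\kappa(\tau)=\tau$ for $\tau\le1$ and $\kappa(\tau)=0$ for $\tau\ge2$. Set
\[
v^0=\eps\rho^{5/4}\kappa(\mu/\rho),\qquad \zeta^0=\chi-v^0_\mu=\eps\rho^{1/4}\big(1-\kappa'(\mu/\rho)\big).
\]
On the support of $v^0$ we have $\rho\le R\le3\rho$. Each term of $\dbB v^0$ is $\eps$ times a smooth bounded function of $\mu/\rho$, multiplied either by $\rho^{-3/4}\partial\rho\wedge\bar\partial\rho$ or by $\rho^{1/4}\partial\bar\partial\rho$. So (a) gives
\begin{equation}\label{eq-approx}
\|\dbB v^0\|_{1/2}+\|v^0_{\mu\mu}\|_{1/2}+\|d_Bv^0_\mu\|_{1/2}\le C\eps .
\end{equation}
The function $\zeta^0$ is supported in $\{\mu\ge\rho\}$ and satisfies $|\zeta^0|_p\le C\eps\rho^{1/4}$. Hence
\[
\|\zeta^0\|'+\|e^{-\mu}\zeta^0\|_{1/2}\le C\eps .
\]
By \eqref{eq-linear}, the error $E^0=\Delta v^0-e^{-\mu}\chi$ satisfies $\|E^0\|_{1/2}\le C_1\eps$, with $C_1$ independent of $\eps$.

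\emph{Step 3: the exact solution.} For $v=v^0+Gf$ our equation becomes
\[
f=-E^0+Q(v^0+Gf).
\]
Let $\|f\|_{1/2}\le2C_1\eps$. By Step 2 and Theorem \ref{thm-poisson}, the pair $(\dbB v,\zeta)$ has size at most $C\eps$, and it is a Lipschitz function of $f$ with a constant independent of $\eps$. By Step 1, for small $\eps$ the right side is a contraction of this ball of $\mathcal C$ into itself. Let $f$ be its fixed point. Then
\[
\|\dbB v\|_{1/4}+\|\Lambda-1\|_{1/4}+\|\zeta\|'\le C\eps,
\]
so \eqref{eq-convex} holds and Theorem \ref{thm-flow} applies.

Put $\tau=e^\chi/(|W|^2+e^\chi)$ and $\gamma=dW/W-\partial\chi$. Where $W\ne0$,
\begin{equation}\label{eq-positive}
\ddb\log(|W|^2+e^\chi)=\tau\,\ddb\chi+\tau(1-\tau)\,\ii\,\gamma\wedge\bar\gamma .
\end{equation}
At $W=0$ the same form equals $\ddb\chi+e^{-\chi}\ii\,dW\wedge d\bar W$. By (b) it is positive in both cases. Hence $\Ric(\omega_v)>0$.

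\emph{Step 4: the geometry of $g_v$.} For $u=Gf$, the mixed component of $\partial\bar\partial u$ is $\Theta\,\partial_Bu_\mu\wedge d\bar w/\bar w$, whose norm is $\sqrt\Theta\,|\partial_Bu_\mu|$. Together with \eqref{eq-approx}, this gives $\sqrt\Theta\,|\partial_Bv_\mu|\le C\eps$. On $\{\mu\ge1\}$ it also bounds the first two derivatives of $\partial_Bv_\mu$. By \eqref{eq-metric}, $\Psi_v^*g_v$ is uniformly equivalent to the product metric, and has bounded curvature on $\{\mu\ge1\}$.

It remains to consider $\{\mu\le2\}$, over a ball of fixed size around a point $b_0\in B$. There we use the holomorphic fibre coordinate
\[
e^{-\chi(b_0)/2}W=w\,e^{(\chi-\chi(b_0)-\zeta)/2}.
\]
The change from $w$ to this coordinate is $C\eps$-close to the identity in $C^4$. We also have
\[
\mathcal F=-v(b,0)+\Big(\mathcal F_0-\mu\zeta+\int_0^\mu\zeta\,d\mu'\Big).
\]
The bracket is bounded in $C^4$, and so is the form $\dbB v(\cdot,0)$. Thus $\omega_v$ is uniformly positive and bounded in $C^2$ in these coordinates, independently of $b_0$. Its curvature is therefore bounded.
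\end{proof}

\subsection{A base of infinite topological type}
Let $B_\infty$ be the surface of Subsection \ref{sub-akl} with
\[
\mathcal P=\{(0,\pm2^i,0)\mid i\ge1\},
\]
and let $o$ be any fixed point of the circle. We write $\langle x\rangle=1+|x|$ and $\mathrm L=\log(2+|x|)$. Summing separately over $|p|\le2\langle x\rangle$ and $|p|>2\langle x\rangle$ gives
\begin{equation}\label{eq-V}
\frac c{\langle x\rangle}\le V\le\frac{C\,\mathrm L}{\langle x\rangle}+\frac1{2\dist(x,\mathcal P)} .
\end{equation}
Define
\[
\phi(x)=\sum_{p\in\mathcal P}\big(|x-p|-|p|\big).
\]
This is the K\"ahler potential given by the Legendre transform of \cite{HKLR}, as we check below. The terms for $p$ and $-p$ have a sum between $0$ and $|x|^2/|p|$. In particular $\phi\ge0$.

\begin{lemma}\label{lem-potential}
The function $\phi$ is a smooth exhaustion of $B_\infty$ with $\ddb\phi=\omega$. For a large constant $C_0\ge1$, the function $\rho=(\phi+C_0)^{1/2}$ has bounded gradient, and
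\[
\ddb\rho^{1/4}\ge c\rho^{-7/4}\omega .
\]
Moreover $\rho$ is comparable to $\sqrt{\langle x\rangle\mathrm L}$ and to $1+d(o,\cdot)$.
\end{lemma}

\begin{proof}
We use subscripts for derivatives on $\RR^3$. Since $x_1=0$ on $\mathcal P$, we have $\phi_1=2x_1V$. Also $\Delta_{\RR^3}\phi=4V$. Hence
\[
Jd\phi=2x_1\eta+\phi_2\,dx_3-\phi_3\,dx_2 .
\]
Now use $d\eta=*dV$, $\phi_{1j}=2x_1V_j$ for $j=2,3$, and $\phi_{22}+\phi_{33}=2V-2x_1V_1$. We find $dJd\phi=2\omega$, that is, $\ddb\phi=\omega$ away from the fixed points. As $\phi$ is continuous and $\Delta\phi=2$, it is smooth at the fixed points too.

Let $k$ be the number of $p\in\mathcal P$ with $|p|\le|x|$. For large $|x|$ it is comparable to $\mathrm L$. The sum of $|p|$ over these points is at most $4|x|$. A pair $\pm p$ with $|p|>|x|$ contributes at most $|x|^2/|p|$ to $\phi$, and at most $C|x|/|p|$ to its gradient. Therefore
\[
\phi=\big(k+O(1)\big)|x|,\qquad |\nabla_{\RR^3}\phi|\le k+O(1),\qquad 2V\ge\sum_{|p|\le|x|}\frac1{|x|+|p|}\ge\frac{k-O(1)}{|x|}.
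\]
By \eqref{eq-gh}, $|\partial\phi|^2\le(1+o(1))\phi$ as $|x|\to\infty$. Choose $C_0$ so that $|\partial\phi|^2\le\frac{16}{15}\rho^2$ everywhere. Then $\nabla\rho$ is bounded, and
\[
\ddb\rho^{1/4}=\frac18\rho^{-7/4}\Big(\omega-\frac78\rho^{-2}\,\ii\,\partial\phi\wedge\bar\partial\phi\Big)\ge\frac1{120}\rho^{-7/4}\omega .
\]
The formula for $\phi$ shows that $\rho^2$ is comparable to $\langle x\rangle\mathrm L$, and the gradient bound gives $\rho\le C(1+d(o,\cdot))$.

For the converse, we follow a horizontal lift of the segment from $0$ to $x$, and then a fibre. The fibre has length at most $C\langle x\rangle^{1/2}$. By \eqref{eq-V}, the lift has length at most
\[
C\int_0^{|x|}\Big(\sqrt{\mathrm L(x)/(1+t)}+\dist\big(t,\{2^i\}_{i\ge1}\big)^{-1/2}\Big)dt\le C\sqrt{\langle x\rangle\mathrm L}.\qedhere
\]
\end{proof}

In particular $B_\infty$ is complete, and it is Stein by Grauert's theorem.

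\begin{lemma}\label{lem-curv}
On $B_\infty$ we have $|\Rm|\le C\,\mathrm L^2/\langle x\rangle$.
\end{lemma}

\begin{proof}
For $p\in\mathcal P$ with $|p|=2^i$, put $\lambda_p=|p|/(4i)$. Suppose first that $|x-p|\ge\lambda_p$ for every $p$. Then $d:=\dist(x,\mathcal P)\ge c\langle x\rangle/\mathrm L$. The function $V$ is positive and harmonic on the ball of radius $d$ about $x$, so $|\nabla^jV|\le C_jVd^{-j}$. In the natural orthonormal frame, the curvature is a linear combination of the components of $V^{-2}\nabla^2V$ and $V^{-3}\nabla V\otimes\nabla V$. Thus $|\Rm|\le C/(Vd^2)$, and \eqref{eq-V} gives the claim.

Near $p$ we write $x=p+\lambda_px'$. Then $g/\lambda_p$ is the Gibbons--Hawking metric of $1/(2|x'|)+H$, where $H$ is harmonic on $\{|x'|<2\}$ and $0\le H\le C$, with $C$ independent of $p$. These metrics form a $C^\infty$ precompact family over $\{|x'|\le1\}$. So $|\Rm|\le C/\lambda_p$ there, which is stronger than the claim.
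\end{proof}

\begin{theorem}\label{thm-base}
The surface $B_\infty$, with the function $\rho$ of Lemma \ref{lem-potential}, satisfies the assumption $(*)$.
\end{theorem}

\begin{proof}
Fix $\delta=1/40$ and put $\ell(b)=c\rho(b)^{1-\delta}$. By Lemmas \ref{lem-potential} and \ref{lem-curv}, we can choose $c$ so small that on $B(b,\ell(b))$ the function $\rho$ varies by at most a factor two, and $|\Rm|\le\ell(b)^{-2}$. The metric is Ricci-flat, so the derivatives of the curvature obey the corresponding scaled bounds. In particular they are bounded, and interior estimates hold with uniform constants at all scales up to $\ell(b)$.

Apply these estimates to $\phi$, which has $\Delta\phi=2$ and oscillates by at most $C\rho\ell$ on this ball. We get $|\nabla^j\phi|\le C_j\rho\ell^{1-j}$, and hence $|\nabla^j\rho|\le C_j\ell^{1-j}$, for $j\ge1$. With Lemma \ref{lem-potential}, this proves (a) and (b).

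To prove (c), let $K$ denote the supremum appearing in it. For $r\le\min\{L,\ell(b)\}$, the interior estimate reads
\begin{equation}\label{eq-interior}
|\nabla^2h(b)|\le C\big(r^{-2}\osc_{B(b,r)}h+K\big).
\end{equation}
Let $L_0$ be a large constant. There are two cases.

\begin{enumerate}
\item Suppose that $L\le L_0$ or $\rho(b)\ge L^{1-\delta}$. Take $r=\min\{L,\ell(b)\}$, so that $r\ge cL^{1-2\delta}$. Since $|h|\le L^2K$, inequality \eqref{eq-interior} gives $|\nabla^2h(b)|\le CL^{4\delta}K$.

\item Suppose that $L>L_0$ and $\rho(b)<L^{1-\delta}$. Put $a=L^{2-\delta}$ and $a'=C\rho(b)^2$. By Lemma \ref{lem-potential}, for suitable $C$ and large $L_0$ we have $1\le a'\le a/2$ and
\[
B(b,\ell(b))\subset\pi^{-1}\{|x|\le a'\},\qquad \pi^{-1}\{|x|\le a\}\subset B(b,L).
\]
Regard $h$ as a function on $U=\{|x|\le a\}$. By \eqref{eq-gh}, $|\Delta_{\RR^3}h|\le2KV$. On $U$, the function $V$ is bounded by a constant times a sum of at most $C\log L$ functions $|x-p|^{-1}$ with $|p|\le2a$. Here the more distant poles are accounted for by one term with $p=0$.

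The mean of $|x-p|^{-1}$ over any sphere of radius $t$ is at most $1/t$. It follows that a source on $U$ bounded by $|x-p|^{-1}$ has a Newton potential bounded by $Ca$, whose oscillation on $\{|x|\le a'\}$ is at most $Ca'\log(Ca/a')$. Hence the Newton potential $h_1$ of $\Delta_{\RR^3}h$ on $U$ satisfies
\[
|h_1|\le CKa\log L,\qquad \osc_{\{|x|\le a'\}}h_1\le CKa'\log^2L .
\]
The difference $h-h_1$ is bounded, and harmonic off a finite set, so it is harmonic in $U$. It is bounded by $CKL^2$, and the gradient estimate shows that it oscillates by at most $CKL^2a'/a$ on $\{|x|\le a'\}$. Altogether
\[
\osc_{B(b,\ell(b))}h\le CK\rho(b)^2L^\delta .
\]
Now \eqref{eq-interior} with $r=\ell(b)$ gives $|\nabla^2h(b)|\le C\rho(b)^{2\delta}L^\delta K\le CL^{3\delta}K$.
\end{enumerate}
Since $4\delta<1/8$, this proves (c).
\end{proof}

\subsection{Positive Ricci curvature without compactification}
We can now prove the last two theorems of the introduction.

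\begin{theorem}\label{thm-main}
For every $n\ge3$, the Stein manifold $M=B_\infty\times\CC^{n-2}$ has $b_2(M)=\infty$ and carries a complete K\"ahler metric with positive Ricci curvature and bounded curvature tensor. It is not homotopy equivalent to a Zariski open subset of any compact complex space.
\end{theorem}

\begin{theorem}\label{thm-top}
For every $n\ge2$, there is a complete K\"ahler metric on $\CC^n$ with positive Ricci curvature, bounded curvature tensor and $\int_{\CC^n}\Ric^n=\infty$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Theorems \ref{thm-exist} and \ref{thm-base} give the metric on $B_\infty\times\CC$. For $n>3$ we take its product with $n-3$ cigars. By Subsection \ref{sub-akl}, $b_2(M)=b_2(B_\infty)=\infty$.

A compact complex space has a finite triangulation in which a given closed analytic subset is a subcomplex \cite{Lo}. The complement of that subset therefore has finite Betti numbers, and cannot be homotopy equivalent to $M$.
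\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-top}]
Let $m=n-1$, and let $B=\CC^m$ be flat, with the scalar circle action and $\rho=(1+|z|^2)^{1/2}$. Condition (a) is clear, and (c) is the usual interior estimate. The computation in Lemma \ref{lem-potential} gives $\ddb\rho^{1/4}\ge c\rho^{-7/4}\omega_B$, which implies (b). So Theorem \ref{thm-exist} applies. Integrating the top power of \eqref{eq-positive} along the fibres, we obtain
\[
\int_{\CC^n}\Ric^n=2\pi(m+1)\int_0^1\tau^md\tau\int_B(\ddb\chi)^m\ge c\int_{\CC^m}\rho^{-7m/4}\,\omega_B^m=\infty .\qedhere
\]
\end{proof}

\begin{remark}
The metrics of Theorem \ref{thm-main} are bi-Lipschitz to products with a cigar factor, so their volume growth is not maximal. They are therefore consistent with the compactification theorems of \cite{Mok,Liu}, and they show that the hypotheses on the geometry at infinity in those theorems cannot be replaced by boundedness of the curvature.
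\end{remark}

\end{document}
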